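\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Free boundary regularity and jumps of the time derivative in nonlocal time-dependent obstacle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the parabolic obstacle problem for stable operators of order $\alpha$ with a smooth moving obstacle. For $1\le\alpha<2$ we prove, without any monotonicity or density hypothesis, that the free boundary is a $C^{1,\beta}$ hypersurface of space-time near every nondegenerate point. The time derivative is discontinuous exactly where this hypersurface is horizontal. For the fractional Laplacian in dimension $n\le3$ this happens only for a null set of times. We also find the optimal regularity in space for every $\alpha\in(0,2)$; it is lower than in the time-independent problem.
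\end{abstract}

AMS Subject Classifications: 35R35, 35R11, 35B65.

\textbf{Keywords}: Obstacle problem, moving obstacles, free boundary regularity, nonlocal operators.

\section{Introduction}

Much of the theory of parabolic obstacle problems rests on monotonicity in time. When the obstacle is at rest and also serves as initial datum, the solution increases and the coincidence set can only recede. A moving obstacle, on the other hand, can run into the solution at a positive speed. The coincidence set then advances, possibly with infinite velocity, and the time derivative can jump.

For nonlocal operators of order $\alpha\in(0,2)$ the monotone problem is well developed. Caffarelli and Figalli \cite{CF} proved that solutions for the fractional Laplacian are $C^{1,\alpha/2}$ in space. The regularity of the free boundary was obtained by Barrios, Figalli and Ros-Oton \cite{BFR} for $\alpha>1$, by Ros-Oton and Torres-Latorre \cite{RT} for $\alpha<1$, and by Figalli, Ros-Oton and Serra \cite{FRS} for $\alpha\ge1$ and general stable kernels. In all these works $u_t\ge0$.

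Without monotonicity, the free boundary has been studied for the heat equation \cite{CPS,MR}, and for the Signorini problem and its fractional analogue \cite{ACM1,ACM2,PZ}, where monotonicity formulas are available. For second order equations in one dimension, $u_t$ is continuous at almost every time \cite{BDM}. The nonlocal problem with a moving obstacle was proposed by Athanasopoulos, Caffarelli and Milakis in \cite{ACM1}. In \cite{ACM3} they showed that $(u-\psi)_t^+$ is continuous, where $\psi$ is the obstacle, and they obtained a H\"older estimate for $u_t$ at points where the coincidence set has positive parabolic density. These results were meant as a step toward the regularity of the free boundary. That question remained open, and so did the description of the set where $u_t$ jumps.

Here we answer both questions for $1\le\alpha<2$. In \S\ref{sec:fb} we prove that at each free boundary point either $u-\psi=O(r^{2-\eps})$ in parabolic cylinders of radius $r$, for every $\eps>0$, or the free boundary is a $C^{1,\beta}$ hypersurface of space-time nearby (Theorem \ref{thm:fb}). The second alternative allows the front to advance, recede or turn around. It also includes all the \emph{impact points}, where the obstacle hits the solution at a positive speed.

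In \S\ref{sec:time} we show that $u_t$ is discontinuous exactly at the impact points, and that these are the points where the hypersurface has a horizontal tangent plane (Theorem \ref{thm:time}). For smooth kernels the times at which they occur form a set of Hausdorff dimension at most $(n-1)/(4-\alpha)$. Thus, if $n\le3$, for almost every $t$ the time derivative is continuous at every point of $\R^n\times\{t\}$ (Theorem \ref{thm:dim}).

In \S\ref{sec:opt} we prove that the $C^{1,\alpha/2}$ estimate of \cite{CF} fails for moving obstacles. The optimal regularity in space is $C^{1,\alpha-1}$ if $\alpha>1$, and $C^1$ with a logarithmic modulus if $\alpha=1$. If $\alpha<1$, solutions are in general only Lipschitz and $u_t$ can be discontinuous during a whole interval of time.

We blow up at scales selected by a growth condition, as in \cite{CRS,BFR,FRS}. Two tools replace monotonicity. The first (\S\ref{sec:pos}) is a positivity lemma which holds whatever the speed of the free boundary. It adapts Caffarelli's use of the solution itself as a barrier \cite{C}, and it leads to a decay of oscillation in the spirit of the boundary Harnack inequalities of \cite{RS,FRS}. The second (\S\ref{sec:global}) is an estimate for coincidence sets that are thin in the past. Together they show that all blow-ups are traveling waves. One case of this classification, the increasing solutions for $\alpha>1$, is quoted from \cite{BFR,FRS}. Exceptional free boundary points also appear as critical points of a time function in the monotone problems of \cite{RT,CCT}.

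Like \cite{CF,BFR,FRS}, we work in $\R^n$ with translation invariant operators; the measurable kernels and bounded domains of \cite{ACM3} are not covered. We do not study the structure of the degenerate set. For $\alpha<1$ we describe the free boundary only near impact points.

\section{Setting of the problem. Basic estimates.}

Let $0<\alpha<2$ and
$$\LL u(x)=\frac12\int_{\R^n}\big(u(x+y)+u(x-y)-2u(x)\big)K(y)\,dy,\qquad H=\partial_t-\LL,$$
where $K$ is even, homogeneous of degree $-n-\alpha$, and $\Lambda^{-1}\le K\le\Lambda$ on the unit sphere. The symbol of $-\LL$ is $A(\xi)=\int(1-\cos\xi\cdot y)K(y)\,dy$. Let $\psi(x,t)$ and $\phi(x)\ge\psi(x,0)$ be smooth, and bounded together with each of their derivatives. We consider the bounded solution of
\begin{equation}\label{problem}
\min\{Hu,\ u-\psi\}=0\quad\text{in }\R^n\times(0,T),\qquad u(\cdot,0)=\phi .
\end{equation}
We write $z=(x,t)$, $D=(\nabla,\partial_t)$, and $\xi=(\xi_x,\xi_t)$ for vectors of $\R^{n+1}$. We set
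$$\|z\|=\max\{|x|,|t|^{1/\alpha}\},\qquad Q_r(z_0)=\{\|z-z_0\|<r\},\qquad Q_r=Q_r(0),\qquad P_r(x,t)=(rx,r^\alpha t).$$

We recall the a priori bounds (cf.\ \cite{ACM1,BFR}). The solution is the limit of the solutions of $Hu^\eps=b((u^\eps-\psi)/\eps)$, $u^\eps(\cdot,0)=\phi$, where $b$ is smooth, convex, Lipschitz, positive on $(-\infty,0)$ and zero on $[0,\infty)$. By the maximum principle the right-hand side is at most $\|H\psi\|_\infty$. Moreover
$$Hu^\eps_\xi=\eps^{-1}b'\cdot(u^\eps_\xi-\psi_\xi),\qquad Hu^\eps_{\xi\xi}\ge\eps^{-1}b'\cdot(u^\eps_{\xi\xi}-\psi_{\xi\xi}),\qquad b'\le0 .$$
At $t=0$ we have $b=b'=0$, so $u^\eps_t=\LL\phi$ and $u^\eps_{tt}=\LL^2\phi$. The maximum principle then shows that $v=u-\psi$ satisfies
\begin{equation}\label{basic}
0\le v\le C,\quad |Dv|\le C,\quad D^2v\ge-C,\quad Hv=f+\mu,\quad 0\le\mu\le C\mathbf 1_{\{v=0\}},
\end{equation}
with $f=-H\psi$. The third bound is the semiconvexity, or quasiconvexity, of $v$. It implies that one-sided derivatives exist everywhere. \emph{From now on $\partial_t$ denotes the left derivative.}

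\begin{defn}
The free boundary is $\Gamma=\partial\{v>0\}\cap\{0<t<T\}$. For $z\in\Gamma$ let $J(z)=-v_t(z)\ge0$. The set of impact points is $\Sigma=\{z\in\Gamma:J(z)>0\}$.
\end{defn}

By semiconvexity, $v_t(x_0,t)\to-J(z_0)$ as $t\uparrow t_0$, for every $z_0\in\Gamma$. In local arguments we multiply $v$ by a cutoff in $t$ which equals one near the time under study. Then \eqref{basic} holds in all of $\R^{n+1}$, with $f$ bounded, Lipschitz, and unchanged near that time.

We use the following interior estimate, which is \cite[Theorem 1.3]{FR1} applied to a truncation of $g$. Let $0<\sigma<\min\{1,\alpha\}$. If $|Hg|\le N\rho^{-\alpha}$ in $B_\rho\times(-\rho^\alpha,0)$ in the sense of distributions, and $|g|\le N(1+|x|/\rho)^\sigma$ in $\R^n\times(-\rho^\alpha,0)$, then
\begin{equation}\label{interior}
|g(z)-g(z')|\le CN\big(\|z-z'\|/\rho\big)^\sigma\qquad\text{in }Q_{\rho/2}\cap\{t\le0\}.
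\end{equation}

Blow-ups may grow too fast for $\LL$ to be defined, so we subtract a constant from the operator. Let $\LL_0$ be the operator with kernel $K\mathbf 1_{B_1}$.

\begin{defn}
Let $V\ge0$ be semiconvex in $\R^{n+1}$, with $|DV|\le C(1+\|z\|)^\sigma$ for some $\sigma<\min\{1,\alpha\}$, and let $f$ be Lipschitz. Set
$$F(x,t)=f(x,t)+\int_{|y|>1}\big(V(x+y,t)-V(x,t)-V(y,0)\big)K(y)\,dy .$$
We call $V$ a solution with forcing $f$ if, in the sense of distributions,
\begin{equation}\label{sol}
V_t-\LL_0V\ge F\ \text{ in }\R^{n+1},\qquad V_t-\LL_0V=F\ \text{ in }\{V>0\}.
\end{equation}
\end{defn}

The function $v$ is a solution, with forcing $f$ plus a constant. If $V$ is a solution and $c>0$, then $cV(z_0+P_r\,\cdot)$ is a solution with forcing $cr^\alpha f(z_0+P_r\,\cdot)$ plus a constant.

\begin{lemma}\label{lem:point}
A solution $V$ is $C^1$ in $\{V>0\}$, and \eqref{sol} holds at every point. In particular, for $h\in\R^{n+1}$ the function $g=V(\cdot+h)-V$ satisfies, pointwise,
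\begin{equation}\label{incr}
g\ge0\ \text{ on }\{V=0\},\qquad Hg\ge f(\cdot+h)-f\ \text{ in }\{V>0\}.
\end{equation}
\end{lemma}

\begin{proof}
In $\{V>0\}$ we have $H\partial_\xi V=\partial_\xi f$. By \eqref{interior} with an exponent larger than $\alpha-1$, both $DV$ and $\LL_0V$ are continuous there.

The second differences of $V$ are at least $-C|y|^2$. Hence $\LL_0V$ is defined everywhere with values in $(-\infty,\infty]$. It is lower semicontinuous by Fatou's lemma, and by Tonelli's theorem it is locally integrable and represents the distribution $\LL_0V$. So the inequality in \eqref{sol} holds a.e. Given $z=(x,t)$, take points $z_j=(x_j,t-s_j)$ at which it holds, with $s_j\downarrow0$ and $|x_j-x|=o(s_j)$. By semiconvexity
$$V_t(z_j)\le s_j^{-1}\big(V(x_j,t)-V(z_j)\big)+Cs_j\to V_t(z),$$
and lower semicontinuity gives the inequality at $z$.
\end{proof}

\begin{lemma}\label{lem:space}
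Let $\omega_\alpha(r)=r^{\alpha-1}$ if $\alpha>1$, and $\omega_1(r)=1/|\log r|$. If $\alpha\ge1$, then $\nabla v$ is continuous in $(x,t)$ and
$$|\nabla v(x,t)-\nabla v(x',t)|\le C\omega_\alpha(|x-x'|)\qquad\text{for }|x-x'|\le1/4 .$$
\end{lemma}

\begin{proof}
Fix $(x,t)$. The function $\varphi(y)=v(x+y,t)+v(x-y,t)-2v(x,t)+C|y|^2$ is convex and nonnegative, and $\varphi(0)=0$. By Lemma \ref{lem:point}, $\int_{B_1}\varphi K\le C$. Let $m(r)$ be the maximum of $\varphi$ on $\overline B_r$. By convexity $\varphi\ge m(r)$ on a half-space that meets $\overline B_r$, and so on a fixed fraction of $B_{4r}\setminus B_{2r}$. Therefore $\sum_{j\ge2}2^{j\alpha}m(2^{-j})\le C$. Since $m(r)/r$ is nondecreasing, $m(r)\le Cr\omega_\alpha(r)$. If $\ell$ is a subgradient of $v(\cdot,t)$ at $x$, it follows that
$$|v(x+y,t)-v(x,t)-\ell\cdot y|\le C|y|\,\omega_\alpha(|y|).$$
Comparing these expansions at $x$ and $x'$ gives the estimate. Joint continuity follows because $v$ is continuous.
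\end{proof}

\section{Blow-up sequences. A positivity lemma.}\label{sec:pos}

In \S\S\ref{sec:pos}--\ref{sec:time} we assume $1\le\alpha<2$. The point of this section is that a convex solution is a strict subsolution of $\partial_t-\LL_0$ near its zero set. It can therefore be used as a barrier, with no information on the free boundary.

\begin{defn}
A sequence of solutions $V_k$ with forcings $f_k$ is admissible if, for some $\kappa\in(1,2)$, $C$ and $\eta_k\to0$,
\begin{equation}\label{adm}
V_k\le C(1+\|z\|)^\kappa,\quad |DV_k|\le C(1+\|z\|)^{\kappa-1},\quad D^2V_k\ge-\eta_k,\quad |Df_k|\le\eta_k,
\end{equation}
and $V_k$ converges locally uniformly to a function $V$ which vanishes somewhere but not identically. Such a limit is called a global solution.
\end{defn}

By dominated convergence $F_k-f_k$ converges locally uniformly. Testing \eqref{sol} in a ball where $V>0$, we see that $f_k$ tends to a constant. So $V$ is a convex solution with constant forcing, it satisfies the growth bounds in \eqref{adm}, and $F_k\to F$ locally uniformly.

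\begin{lemma}\label{lem:global}
Let $V$ be a global solution.
\begin{itemize}
\item[(a)] If $V(\cdot,t_0)\equiv0$ for some $t_0$, then $V=c(t_1-t)_+$ and $F\equiv-c$, for some $t_1$ and $c>0$.
\item[(b)] $F<0$ on $\{V=0\}$.
\item[(c)] The set $\{V=0\}$ has nonempty interior.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By convexity $V$ depends only on $t$. Then $F$ is constant and $V_t\ge F$, with equality where $V>0$. At a zero of $V$ we get $F\le0$, and the claim follows.

(b) If $V(z_0)=0$, Lemma \ref{lem:point} gives
$$F(z_0)\le V_t(z_0)-\int_{B_1}V(x_0+y,t_0)K(y)\,dy\le0 .$$
Suppose $F(z_0)=0$. Then $V(\cdot,t_0)=0$ in $B_1(x_0)$. In this ball $F(\cdot,t_0)$ is convex, nonpositive, and zero at the center, so it vanishes. Taking its second differences we find $V(y+h,t_0)+V(y-h,t_0)=2V(y,t_0)$ for $|y-x_0|\ge1$ and $|h|<1$. Following the rays from $x_0$ we get $V(\cdot,t_0)\equiv0$. Then $F<0$ by (a), a contradiction.

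(c) Otherwise the convex set $\{V=0\}$ is null and the equation in \eqref{sol} holds a.e. Then $H\partial_\xi V=0$ in $\R^{n+1}$. By \eqref{interior} with $\sigma>\kappa-1$ and $\rho\to\infty$, $V$ is affine. Being nonnegative and having a zero, it vanishes identically, which is excluded.
\end{proof}

\begin{lemma}\label{lem:pos}
Let $V_k\to V$ be admissible and $0<\sigma<1$. There is $\eps>0$ such that the following holds for all large $k$. Let $g$ be a finite combination, with nonnegative coefficients, of functions $V_k(\cdot+h)-V_k$. If
$$Hg\ge-\eps\ \text{ in }Q_3\cap\{V_k>0\},\qquad g\ge V\mathbf 1_{Q_3}-\eps(1+|x|)^\sigma\ \text{ for }|t|<3^\alpha,$$
then $g\ge V_k/2$ in $Q_1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:global}(b) there is $c>0$ such that $F_k\le-c$ on $\overline Q_3\cap\{V\le c\}$ for large $k$. Let $\eps\le c/10$, and let $k$ be so large that $|V_k-V|\le\eps$ in $Q_3$. Take a smooth $\zeta\ge0$ with $\zeta=0$ in $Q_1$ and $\zeta=1$ outside $Q_2$. In $Q_3$ we have
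$$G:=g-\tfrac12V_k+5\eps\zeta\ \ge\ \tfrac12V-5\eps+5\eps\zeta .$$
If the conclusion fails, $G$ attains a negative minimum over $\overline Q_3$ at some $z_1\in Q_2$. There $V\le10\eps$ and $g\le6\eps$. Also $V_k(z_1)>0$, since $g\ge0$ on $\{V_k=0\}$. Hence at $z_1$
$$(\partial_t-\LL_0)g=Hg+\int_{|y|>1}\big(g(x_1+y,t_1)-g(z_1)\big)K(y)\,dy\ge-C\eps ,$$
and so $0\ge(\partial_t-\LL_0)G\ge-C\eps-F_k/2\ge-C\eps+c/2$. This is impossible for small $\eps$.
\end{proof}

Taking $g=0$, after a translation and a dilation, we obtain a nondegeneracy property:
\begin{equation}\label{nondeg}
\text{if $V=0$ near $z$, then $V_k=0$ in a fixed neighborhood of $z$ for all large $k$.}
\end{equation}

We say that a sequence of derivatives $g_k=\partial_{\xi_k}V_k$ is \emph{controlled} if $|g_k|\le C(1+\|z\|)^{\sigma}$ for some $\sigma<1$, and $\|\partial_{\xi_k}f_k\|_\infty\to0$. The vectors $\xi_k$ may be unbounded.

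\begin{prop}\label{prop:compare}
Let $V_k\to V$ be admissible and let $g_k$, $w_k$ be controlled. Assume that $g_k^-\to0$ in $L^\infty_{\rm loc}$, and that $\limsup g_k(z_*)>0$ at some $z_*\in\{V>0\}$ with $t_*<-4^\alpha$. Then there is $\theta>0$ such that, along a subsequence,
$$g_k\ge\theta(w_k+V_k)\quad\text{a.e.\ in }Q_1 .$$
\end{prop}

By Lemma \ref{lem:global}(a), the times at which $\{V>0\}$ has a nonempty slice form an interval unbounded from below. In particular $\{V>0\}$ always contains points with $t_*<-4^\alpha$.

\begin{proof}
By \eqref{interior}, a subsequence of $g_k$ converges weakly$^*$ in $L^\infty_{\rm loc}$, and locally uniformly in $\{V>0\}$, to some $g\ge0$ with $g(z_*)>0$ and $Hg=0$ in $\{V>0\}$. Since $K>0$, if $g$ vanishes at a point of $\{V>0\}$ then it vanishes on the whole time slice of $\{V>0\}$ through that point. Positivity also propagates forward along vertical segments in $\{V>0\}$, by comparison with $ce^{-Ct}\zeta(x)$ for a bump function $\zeta$. Therefore $g>0$ in $\{V>0\}\cap\{t\ge t_*\}$.

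Fix $\sigma<1$ larger than the growth exponents of $g_k$ and $w_k$, and let $\eps$ be given by Lemma \ref{lem:pos}. Choose $M$ such that $Mg>V$ on the compact set $\overline Q_4\cap\{V\ge\eps/8\}$. If $\theta'\in(0,1/2)$ is small, then for large $k$
$$Mg_k-\theta'w_k\ge V\mathbf 1_{Q_4}-\tfrac\eps2(1+|x|)^\sigma\quad\text{a.e.\ in }\{|t|<4^\alpha\}.$$
The left-hand side is $\partial_\xi V_k$ for a vector $\xi$ with $|\partial_\xi f_k|\le\eps$. By \eqref{incr}, Lemma \ref{lem:pos} applies to $(V_k(\cdot+s\xi)-V_k)/s$ for small $s>0$. Letting $s\to0$ we get $Mg_k-\theta'w_k\ge V_k/2$ in $Q_1$.
\end{proof}

\section{Classification of global solutions}\label{sec:global}

We now prove that every global solution is a traveling wave. The first lemma says that, if the coincidence set is thin in the past, each derivative is controlled by its value at a single point. We use it here at large scales, and in \S\ref{sec:time} at small scales.

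\begin{lemma}\label{lem:thin}
Let $V$ be a solution, $h=\partial_\xi V$, $0<\sigma<1$ and $0<8r\le\rho$. Assume that $V>0$ in $B_\rho\times(-2\rho^\alpha,-r^\alpha]$, that $|\partial_\xi f|\le N\rho^{-\alpha}$, and that $|h|\le N(R/\rho)^\sigma$ in $Q_R$ for all $R\ge\rho$. Set $a(s)=h(0,-s^\alpha)$ and $E=N(r/\rho)^\sigma$. Then
$$|a(s)-a(r)|\le CE\ \text{ for }r\le s\le2r,\qquad h^\pm\le a(r)^\pm+CE\ \text{ a.e.\ in }Q_r .$$
\end{lemma}

\begin{proof}
For $-(4r)^\alpha\le t\le-r^\alpha$ we have $|h-a(r)|\le CE(1+|x|/r)^\sigma$. This follows from \eqref{interior} if $|x|<\rho/2$, and from the growth hypothesis otherwise. It proves the first claim.

Let $t_1=-(2r)^\alpha$, let $g=(V(\cdot+s\xi)-V)/s$ with $s>0$ small, and set
$$\Psi=a(r)^-+C_1E\Big[(1+|x|^2/r^2)^{\sigma/2}+C_2r^{-\alpha}(t-t_1)\Big].$$
Note that $\LL(1+|x|^2)^{\sigma/2}$ is bounded and $Er^{-\alpha}\ge N\rho^{-\alpha}$. If $C_1$ and $C_2$ are large, then $H\Psi>N\rho^{-\alpha}$, $g+\Psi\ge0$ at $t=t_1$, and $g+\Psi\to\infty$ as $|x|\to\infty$. By \eqref{incr}, $g+\Psi$ has no negative minimum in $\R^n\times[t_1,r^\alpha]$. Letting $s\to0$ gives the bound for $h^-$. For $h^+$ replace $\xi$ by $-\xi$.
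\end{proof}

The following result is known. For the fractional Laplacian it is \cite[Theorem 3.1]{BFR}, stated there for the extension of $V$. For general $K$ it is the limit case $\eta=0$ of \cite[Theorem 1.1]{FRS}.

\begin{thmA}
Let $\alpha>1$ and let $V$ be a global solution with $V_t\ge0$ and $0\in\partial\{V>0\}$. Then $V=(\ell\cdot x)_+^{1+\alpha/2}$ for some $\ell\in\R^n\setminus\{0\}$.
\end{thmA}

For a unit vector $e\ne(0,1)$ of $\R^{n+1}$ we define $\gamma(e)\in[0,1)$ by
$$\gamma(e)=\frac\alpha2\ \text{ if }\alpha>1,\qquad \gamma(e)=\frac12+\frac1\pi\arctan\frac{e_t}{A(e_x)}\ \text{ if }\alpha=1,$$
where the second expression is $0$ for $e=(0,-1)$. This exponent also appears in \cite{CF,FR2,FRS}.

\begin{prop}\label{prop:class}
Let $V$ be a global solution with $0\in\partial\{V>0\}$. Then $V=U(e\cdot z)$ for a unit vector $e\ne(0,1)$, where $U=0$ on $(-\infty,0]$ and $U'>0$ on $(0,\infty)$. Moreover, for some $c>0$,
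\begin{equation}\label{hopf}
\sup_{Q_\rho}V\ge c\rho^{1+\gamma(e)}\qquad\text{for }\rho\le1 .
\end{equation}
If $\alpha=1$ or $e_t=0$, then $U$ is a multiple of $s_+^{1+\gamma(e)}$. If $e_x=0$, then $V$ is a multiple of $(-t)_+$.
\end{prop}

\begin{proof}
\emph{Step 1: $V$ is one-dimensional if $\alpha>1$.} If $\{V=0\}$ contains a ray of direction $(0,-1)$, then $V_t\ge0$ by convexity and Theorem A applies. Otherwise, being closed and convex,
\begin{equation}\label{below}
\{V=0\}\subset\{t\ge-C(1+|x|)\}.
\end{equation}
Fix $\sigma\in(\kappa-1,1)$ and set $\delta=(\alpha-1)(\sigma-\kappa+1)>0$. Suppose that $|DV|\le CR^\theta$ in $Q_R$ for all $R\ge1$, where $0\le\theta\le\kappa-1$. This is true for $\theta=\kappa-1$. For large $r$, Lemma \ref{lem:thin} applies with $\rho=cr^\alpha$ and $N=C\rho^\theta$, and
$$E\le Cr^{\theta-(\alpha-1)(\sigma-\theta)}\le Cr^{\theta-\delta}.$$
Summing over dyadic $r$, we see that $\theta$ can be replaced by $(\theta-\delta/2)_+$. After finitely many steps $\theta=0$ and the errors are summable. Then $DV(0,t)$ tends to a vector $\mathbf a$ as $t\to-\infty$, and $(\partial_\xi V)^\pm\le(\mathbf a\cdot\xi)^\pm$ in $\R^{n+1}$ for every $\xi$. Hence $\mathbf a\ne0$ and $V$ is a nondecreasing Lipschitz function of $\mathbf a\cdot z$. By \eqref{below}, $\mathbf a_t<0$.

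\emph{Step 2: $V$ is one-dimensional if $\alpha=1$.} Fix $\kappa'\in(\kappa,2)$ and let $R_k$ maximize $R^{-\kappa'}\sup_{Q_R}V$ over $R\ge k$. A subsequence of the convex functions $V_k=V(R_k\,\cdot)/\sup_{Q_{R_k}}V$ is admissible; call its limit $V_\infty$. By Lemma \ref{lem:global}(c) and \eqref{nondeg}, the $V_k$ vanish on a fixed ball, with center $-\xi_0$ say. So $V$ vanishes on the cone over this ball, and by convexity $\partial_{\xi_0}V\ge c|DV|$.

A convex function has no critical point above its minimum. Hence for each $\xi$ the quotient $\partial_\xi V/\partial_{\xi_0}V$ is well defined and bounded in $\{V>0\}$. Let $q_-$ and $q_+$ be its infimum and supremum, and suppose $q_-<q_+$. The sequences
$$g_k=\partial_{\xi-q_-\xi_0}V_k,\qquad \tilde g_k=\partial_{q_+\xi_0-\xi}V_k,\qquad w_k=\partial_{\xi_0}V_k$$
are nonnegative and controlled. The sum $g_k+\tilde g_k=(q_+-q_-)w_k$ has a positive limit at each point of $\{V_\infty>0\}$. By Proposition \ref{prop:compare}, along a subsequence, either $g_k\ge\theta w_k$ or $\tilde g_k\ge\theta w_k$ in $Q_1$. Since $R_k\to\infty$, this contradicts the definition of $q_\pm$. So $DV$ has a constant direction.

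\emph{Step 3: the profile.} We now have $V=U(e\cdot z)$ with $U$ convex, nondecreasing, and positive exactly on $(0,\infty)$. If $e_x=0$, all the claims follow from Lemma \ref{lem:global}(a). Otherwise $W=U'$ is nondecreasing and
\begin{equation}\label{oneD}
e_tW'+A(e_x)(-\partial_{ss})^{\alpha/2}W=0\quad\text{in }(0,\infty).
\end{equation}
Let $\alpha>1$. If we are not in the case of Theorem A, then $e_t<0$ and so $(-\partial_{ss})^{\alpha/2}W\ge0$ in $(0,\infty)$. Hopf's lemma for the fractional Laplacian gives $W\ge cs^{\alpha/2}$ on $(0,1)$, and \eqref{hopf} follows.

Let $\alpha=1$, and let $W(s,y)$ be the Poisson extension of $W$ to $y>0$. The holomorphic function $\Phi=W_s-iW_y$ has positive real part, hence finite nonzero boundary values a.e. On the negative axis $\arg\Phi=-\pi/2$. By \eqref{oneD} and reflection, $e_tW_s-A(e_x)W_y$ vanishes continuously on the positive axis, so there $\arg\Phi=-\arctan(e_t/A(e_x))$ a.e. These values determine the bounded harmonic function $\arg\Phi$. Thus $\Phi$ is a constant multiple of $(s+iy)^{\gamma(e)-1}$, and $W=cs_+^{\gamma(e)}$.
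\end{proof}

\section{Regularity of the free boundary}\label{sec:fb}

We first show that, near a nondegenerate point, the solution is close to a traveling wave at every small scale. We then prove that the direction of $Dv$ is H\"older continuous up to $\Gamma$. For $z\in\Gamma$ set
$$S(z,r)=\sup_{Q_r(z)}v,\qquad v_{z,r}=\frac{v(z+P_r\,\cdot)}{S(z,r)},\qquad\text{so that}\quad Dv_{z,r}=\frac{P_rDv}{S(z,r)}.$$

\begin{defn}
A point $z\in\Gamma$ is degenerate if $S(z,r)=O(r^{2-\eps})$ as $r\to0$, for every $\eps>0$. Otherwise it is regular.
\end{defn}

Impact points are regular, since there $S(z,r)\ge cr^\alpha$. We blow up along pairs $(z,r)$ which satisfy, for some $\kappa\in(1,2)$ and $M\ge1$,
\begin{equation}\label{good}
r^\kappa\le MS(z,r),\qquad S(z,R)\le M(R/r)^\kappa S(z,r)\quad\text{for all }R\ge r .
\end{equation}

\begin{lemma}\label{lem:flat}
Let $z_k\in\Gamma$ and $r_k\to0$ satisfy \eqref{good} with fixed $\kappa$ and $M$. Along a subsequence, $V_k=v_{z_k,r_k}$ is admissible and its limit is a function $U(e\cdot z)$ as in Proposition \ref{prop:class}. Moreover $DV_k\ne0$ in $Q_1\cap\{V_k>0\}$, and $DV_k/|DV_k|\to e$ uniformly on these sets.
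\end{lemma}

\begin{proof}
We have $V_k(0)=0$, $\sup_{Q_1}V_k=1$ and $V_k\le MR^\kappa$ in $Q_R$ for $R\ge1$. The last two bounds in \eqref{adm} hold with $\eta_k=Cr_k^{2-\kappa}$. For $1\le R\le1/r_k$, semiconvexity gives $|DV_k|\le C(R^{\kappa-1}+\eta_kR)\le CR^{\kappa-1}$ in $Q_R$. For larger $R$ we use $|DV_k|\le Cr_k^{1-\kappa}$. So a subsequence is admissible. By \eqref{nondeg} its limit satisfies $0\in\partial\{V>0\}$, and Proposition \ref{prop:class} applies.

If $\xi\cdot e>0$, then $\partial_\xi V_k\ge V_k-V_k(\cdot-\xi)-\eta_k|\xi|^2\ge-o(1)$ locally uniformly, and $\partial_\xi V_k\to\partial_\xi V>0$ in $\{V>0\}$. Proposition \ref{prop:compare} with $w_k=0$ gives $\partial_\xi V_k\ge\theta V_k$ in $Q_1$ along a subsequence. A diagonal argument over a countable dense set of such $\xi$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:scales}
If $z_0$ is regular, there are $\kappa$, $M$ and $r_0>0$ such that \eqref{good} holds for all $z\in\Gamma\cap Q_{r_0}(z_0)$ and all $r\le r_0$.
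\end{lemma}

\begin{proof}
Let $\Phi(z,r)=r^{-\kappa}S(z,r)$, with $\kappa\in(1,2)$ so close to $2$ that $\Phi(z_0,\cdot)$ is unbounded. Call $r$ a \emph{record} at $z$ if \eqref{good} holds with $M=1$. A maximum point of $\Phi(z,\cdot)$ on an interval $[s,\infty)$ is a record, provided the maximum is at least $1$. In particular there are arbitrarily small records at $z_0$.

We may assume that $1+\gamma(e)<\kappa$ for every limit in Lemma \ref{lem:flat} with $z_k\to z_0$. If $\alpha>1$ it suffices to increase $\kappa$. If $\alpha=1$, Lemma \ref{lem:flat} applied to records at $z_0$ shows that $Dv/|Dv|$ tends to some $e_0\ne(0,1)$ as $z\to z_0$ in $\{v>0\}$. Hence all the limits in question have $e=e_0$, whatever $\kappa$ is, and again we increase $\kappa$.

We claim that there is $\rho_0>0$ with the following property: if $z\in\Gamma\cap Q_{\rho_0}(z_0)$ and $r<\rho_0$ is a record at $z$, then $[\rho_0r,r/2]$ contains a record at $z$. If not, take counterexamples $(z_k,r_k)$ for $\rho_0=1/k$ and let $V$ be a limit of $v_{z_k,r_k}$. By \eqref{hopf} there is $\rho<1/2$ with $\rho^{-\kappa}\sup_{Q_\rho}V>4$. So $\Phi(z_k,\rho r_k)>4\Phi(z_k,r_k)$ for large $k$, while $\Phi(z_k,\cdot)\le4\Phi(z_k,r_k)$ on $[r_k/2,\infty)$. The maximum of $\Phi(z_k,\cdot)$ on $[\rho r_k,\infty)$ is then attained in $[\rho r_k,r_k/2]$, a contradiction.

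Choose $s$ with $\Phi(z_0,s)>\max\{1,\rho_0^{-\kappa}\|v\|_\infty\}$. The same inequality holds at all $z\in\Gamma$ near $z_0$, so these points have a record in $[s,\rho_0)$. By the claim, they have a record in $[\rho_0r,r]$ for every $r\le s$. This gives \eqref{good} with $M=\rho_0^{-\kappa}$.
\end{proof}

\begin{thm}\label{thm:fb}
Let $1\le\alpha<2$ and let $u$ solve \eqref{problem}. The regular points form a relatively open subset of $\Gamma$. Near each regular point $z_0$ the set $\{u>\psi\}$ is a $C^{1,\beta}$ domain of $\R^{n+1}$, for some $\beta>0$. Its inner normal $\nu$ is the limit of $Dv/|Dv|$ and is never $(0,1)$. As $r\to0$ and $\Gamma\ni z\to z_0$, the functions $v_{z,r}$ converge locally uniformly to a positive multiple of
$$
\begin{cases}
(-t)_+&\text{if }\nu=(0,-1),\\
(\nu_x\cdot x)_+^{1+\alpha/2}&\text{if }\nu_x\ne0\text{ and }\alpha>1,\\
(\nu_x\cdot x+\nu_tt)_+^{1+\gamma(\nu)}&\text{if }\nu_x\ne0\text{ and }\alpha=1,
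\end{cases}
\qquad\text{where }\nu=\nu(z_0).
$$
\end{thm}

\begin{proof}
Openness follows from Lemma \ref{lem:scales}. Write $\Omega=\{v>0\}$ and $\nu=Dv/|Dv|$. Constants may depend on $v$ and $z_0$. By Lemmas \ref{lem:flat} and \ref{lem:scales} we can take $r_0<1$ so small that, for $z\in\Gamma\cap Q_{r_0}(z_0)$ and $r\le r_0$, we have $Dv\ne0$ in $Q_r(z)\cap\Omega$ and
\begin{equation}\label{angle}
\text{any two values of $P_r\nu$ in $Q_r(z)\cap\Omega$ form an angle of at most $1/10$.}
\end{equation}
Taking $z=z_0$ and $r=r_0$, we find $\xi_0$ such that $w=\partial_{\xi_0}v\ge c|Dv|$ in $Q_{r_0}(z_0)$. From now on $r_1=r_0/2$, $z\in\Gamma\cap Q_{r_1}(z_0)$ and $r\le r_1$. Let $N(z,r)=\sup_{Q_r(z)\cap\Omega}w$.

\emph{Step 1: growth of $w$.} We claim that $|P_r\nu'|\le C|P_r\nu''|$ for any two values $\nu',\nu''$ of $\nu$ in $Q_r(z)\cap\Omega$. This is clear if $\alpha=1$. If $\alpha>1$, note that $|P_r\nu|\asymp r(|\nu_x|+r^{\alpha-1})$, and define $R\ge r$ by $R^{\alpha-1}=r^{\alpha-1}+2|\nu''_x|$. We must show that $|\nu_x'|\le CR^{\alpha-1}$, which is trivial if $R>r_0$. If $R\le r_0$, then $|\nu''_t|\ge1/2$ and $P_R\nu''$ makes an angle of at most $\pi/4$ with the time axis. By \eqref{angle} at scale $R$ we get $|\nu_x'|\le2R^{\alpha-1}$, and the claim is proved.

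The gradient bound in the proof of Lemma \ref{lem:flat}, together with $v(z)=0$, gives $\sup_{Q_r(z)}|P_rDv|\asymp S(z,r)$. Since $|P_rDv|\asymp|P_r\nu|\,w$, the claim yields
\begin{equation}\label{compar}
S(z,r)\asymp|P_r\nu|\,N(z,r),\qquad \frac{w}{N(z,r)}\asymp\frac{|P_rDv|}{S(z,r)}\qquad\text{in }Q_r(z)\cap\Omega .
\end{equation}
We have $|P_r\nu|\le r$ and $|P_R\nu|\ge(R/r)|P_r\nu|$ for $R\ge r$. So by \eqref{good}
\begin{equation}\label{doubling}
N(z,r)\ge cr^{\kappa-1},\qquad N(z,R)\le C(R/r)^{\kappa-1}N(z,r)\quad\text{for }r\le R\le r_1 .
\end{equation}

\emph{Step 2: decay of oscillation.} Fix $\xi$. The quotient $q=\partial_\xi v/w$ is bounded in $Q_{r_0}(z_0)\cap\Omega$. Let $\delta(z,r)$ be its oscillation in $Q_r(z)\cap\Omega$. We claim that $\delta(z,r)\le Cr^\beta$ for some $\beta>0$.

If not, there are $z_k$ and $\rho_k$ with $\rho_k^{-1/k}\delta(z_k,\rho_k)\ge2k$. Choose $r_k\in[\rho_k,r_1]$ which maximizes $r^{-1/k}\delta(z_k,r)$ on this interval up to a factor $1+1/k$, and put $\delta_k=\delta(z_k,r_k)$. Then
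\begin{equation}\label{osc}
\delta_k\ge kr_k^{1/k},\qquad\delta(z_k,Rr_k)\le(1+1/k)R^{1/k}\delta_k\quad\text{for }1\le R\le r_1/r_k .
\end{equation}
In particular $r_k\to0$, and we may assume that $V_k=v_{z_k,r_k}\to V$ is admissible. Let $q_k^-$ and $q_k^+$ be the infimum and supremum of $q$ in $Q_{r_k}(z_k)\cap\Omega$, and let $N_k=N(z_k,r_k)$. Consider
$$g_k=\frac{\partial_\xi v-q_k^-w}{\delta_kN_k},\qquad\tilde g_k=\frac{q_k^+w-\partial_\xi v}{\delta_kN_k},\qquad w_k=\frac w{N_k}=g_k+\tilde g_k,$$
all evaluated at $z_k+P_{r_k}\,\cdot$. These are directional derivatives of $V_k$.

Fix $\sigma\in(\kappa-1,1)$. By \eqref{doubling} and \eqref{osc}, for large $k$ we have $\delta_kN_k\ge cr_k^\sigma$, and $|g_k|+|\tilde g_k|\le CR^\sigma$ in $Q_R$ for $1\le R\le r_1/r_k$. For larger $R$ the same bound follows from $|Dv|\le C$. The corresponding derivatives of the forcing are $O(r_k^{\alpha-\sigma})$. So the three sequences are controlled. In each fixed $Q_R$, $R\ge1$, \eqref{osc} gives
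$$g_k^-+\tilde g_k^-\le\big((1+1/k)R^{1/k}-1\big)w_k\to0 ,$$
and \eqref{compar} at scale $Rr_k$ gives $w_k\ge c_R|DV_k|$. Hence $\liminf w_k>0$ at each point of $\{V>0\}$. By Proposition \ref{prop:compare}, for some $k$ either $g_k\ge\theta w_k$ or $\tilde g_k\ge\theta w_k$ in $Q_1$. That is, either $q\ge q_k^-+\theta\delta_k$ or $q\le q_k^+-\theta\delta_k$ throughout $Q_{r_k}(z_k)\cap\Omega$. Both are absurd.

\emph{Step 3: conclusion.} By Step 2, $\nu$ extends to $\Gamma$ near $z_0$, with $|\nu(z')-\nu(z)|\le C\|z'-z\|^\beta$ for $z\in\Gamma$ and $z'\in\overline\Omega$. Since $w\ge c|Dv|$, the level sets $\{v=\lambda\}$ are uniformly Lipschitz $C^1$ graphs in the direction $\xi_0$. As $\lambda\downarrow0$ they converge uniformly to $\Gamma$, and their normals converge uniformly too. So $\Gamma$ is a $C^{1,\beta/\alpha}$ graph with $\Omega$ on one side.

Finally, let $z_k\to z_0$ and $r_k\to0$. By Lemma \ref{lem:flat}, the direction $e$ of any limit of $v_{z_k,r_k}$ is a limit of $P_{r_k}\nu(z_k)/|P_{r_k}\nu(z_k)|$. Taking $z_k=z_0$ we see that $\nu(z_0)\ne(0,1)$. If $\alpha=1$ or $\nu_x(z_0)\ne0$, this determines $e$, and Proposition \ref{prop:class} gives the stated profile. It does so as well when $\nu(z_0)=(0,-1)$ and $z_k=z_0$. When $\alpha>1$ and $\nu(z_0)=(0,-1)$, the convergence in the statement is to be understood for this fixed center $z=z_0$ only, since moving centers produce traveling waves of all speeds.
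\end{proof}

\section{Continuity of the time derivative}\label{sec:time}

In this section we identify the discontinuities of $u_t$ and estimate their size. The main step is to show that a horizontal tangent plane forces an impact. For this we transfer the semiconvexity of $v$ to the free boundary. In the next two lemmas the origin is a regular point with $\nu=(0,-1)$. Near it $\{v=0\}=\{t\ge\tau(x)\}$, with $\tau\in C^{1,\beta}$, $\tau(0)=0$ and $\nabla\tau(0)=0$.

\begin{lemma}\label{lem:semi}
The function $\tau$ is semiconvex near the origin.
\end{lemma}

\begin{proof}
Let $r_k\to0$, so that $V_k=v_{0,r_k}\to V=(-t)_+$. For $h\in\R^{n+1}$ with $0<|h|\le1/3$ put $h'=(0,5|h|^2)$ and
$$g(z)=|h|^{-2}\big(V_k(z+h-h')+V_k(z-h-h')-2V_k(z)\big).$$
Since $f$ is smooth near $t=0$, \eqref{incr} gives $Hg\ge-o(1)$ in $Q_3\cap\{V_k>0\}$, uniformly in $h$. Using semiconvexity twice,
$$g(x,t)\ge10\big(V_k(x,t)-V_k(x,t+1)\big)-11\eta_k .$$
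The right-hand side is $O((1+\|z\|)^{\kappa-1})$ and tends locally uniformly to $10\min\{V,1\}\ge V\mathbf 1_{Q_3}$. By Lemma \ref{lem:pos} there is $k$ such that $g\ge0$ in $Q_1$ for all $h$. Hence $V_k(z)=0$ whenever $z\in Q_1$ and $V_k(z\pm h-h')=0$. As $\tau$ is Lipschitz, this gives $2\tau(x)\le\tau(x+y)+\tau(x-y)+C|y|^2$ for small $x$ and $y$.
\end{proof}

\begin{lemma}\label{lem:impact}
The origin is an impact point, and $|\tau(x)|\le C_\eps|x|^{2-\eps}$ for every $\eps>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:semi}, $\tau\ge-C|x|^2$. Let $h=\partial_\xi v$ satisfy $h(0,t)\to0$ as $t\uparrow0$. Fix $\sigma<1$ and suppose that $|h|\le CR^\theta$ in $Q_R$ for all $R>0$, where $0\le\theta<\sigma$. This is true for $\theta=0$. For small $r$, Lemma \ref{lem:thin} applies with $\rho=cr^{\alpha/2}$ and $N=C\rho^\theta$, and
$$E\le Cr^{\theta'},\qquad\theta'=\theta+(1-\alpha/2)(\sigma-\theta).$$
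Summing over dyadic scales below $r$ gives $|a(r)|\le Cr^{\theta'}$, and so $|h|\le Cr^{\theta'}$ in $Q_r$. By iteration,
\begin{equation}\label{decay}
|h|\le C_\theta r^\theta\ \text{ in }Q_r,\quad\text{for every }\theta<1 .
\end{equation}
By Lemma \ref{lem:space} this applies to the space derivatives. If $J(0)=0$ it would apply to $v_t$ as well, and the origin would be degenerate. So $J(0)>0$.

Next we claim that $|\nabla v|\le Cr^\theta|v_t|$ in $Q_r$ for small $r$. Given any $r_k\to0$, apply Proposition \ref{prop:compare} to $V_k=v_{0,r_k}$, $g_k=-\partial_tV_k$ and $w_k=\pm r_k^{-\theta}(\partial_iv)(P_{r_k}\,\cdot)$, which is controlled by \eqref{decay}. Since $S(0,r_k)\ge cr_k^\alpha$, we get the bound along a subsequence, and this proves the claim. Thus $|\nabla\tau(x)|\le C\|(x,\tau(x))\|^\theta$. Also $\tau(x)\le|x|^\alpha$ for small $x$, by \eqref{nondeg} and the convergence $v_{0,r}\to(-t)_+$. Hence $|\nabla\tau(x)|\le C|x|^\theta$ for every $\theta<1$.
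\end{proof}

\begin{thm}\label{thm:time}
Let $1\le\alpha<2$ and let $u$ solve \eqref{problem}. For $z_0\in\R^n\times(0,T)$ the following are equivalent:
\begin{itemize}
\item[(i)] $u_t$ is discontinuous at $z_0$;
\item[(ii)] $z_0$ is an impact point;
\item[(iii)] $z_0$ is a regular free boundary point and $\nu(z_0)=(0,-1)$.
\end{itemize}
If $z_0$ is any other regular point and $0<\theta<\gamma(\nu(z_0))$, then $Du$ is $\theta$-H\"older continuous near $z_0$ with respect to $\|\cdot\|$. If $z_0$ is degenerate, then $|v_t|\le C_\eps r^{2-\alpha-\eps}$ in $Q_r(z_0)$ for every $\eps>0$ and all small $r$.
\end{thm}

\begin{proof}
An impact point is regular, and $Dv(x_0,t)\to(0,-J(z_0))$ as $t\uparrow t_0$ by Lemma \ref{lem:space}. So (ii) implies (iii). The converse is Lemma \ref{lem:impact}. At such a point $v_t(x_0,t)$ jumps from $-J(z_0)$ to $0$, so (i) holds. Since $v_t$ is continuous outside $\Gamma$, it remains to prove the two estimates.

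Let $z_0$ be regular with $\nu_x(z_0)\ne0$. By Theorem \ref{thm:fb}, $S(z,r/2)/S(z,r)\to2^{-1-\gamma(\nu(z_0))}$ as $(z,r)\to(z_0,0)$. Hence $S(z,r)\le Cr^{1+\theta}$ for all $z\in\Gamma$ near $z_0$. There $|Dv|\le C|\nabla v|$, so semiconvexity gives $|Dv|\le Cr^\theta$ in $Q_r(z)$. Together with \eqref{interior} this proves the H\"older continuity. At a degenerate point we use $|v_t|\le r^{-\alpha}S(z_0,2r)+Cr^\alpha$ in $Q_r(z_0)$, which also follows from semiconvexity.
\end{proof}

Locally, then, $\Sigma$ is the graph of $\tau$ over its critical set, and the times of discontinuity are the critical values of $\tau$. We have too little regularity to invoke Sard's theorem, and use instead an expansion at each critical point.

\begin{lemma}\label{lem:exp}
Let $K$ be smooth away from the origin, $0\in\Sigma$ and $m\ge2$. If $\tau(x)=O(|x|^{m-\eps})$ for every $\eps>0$, then there is a polynomial $\Pi$ of degree less than $m+2-\alpha$ such that
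$$\tau(x)=\Pi(x)+O(|x|^{m+2-\alpha-\eps})\quad\text{for every }\eps>0 .$$
\end{lemma}

\begin{proof}
The heat kernel $p$ has Fourier transform $e^{-tA}$, where $A$ is homogeneous and smooth away from the origin. So it satisfies the standard bounds
$$|\nabla^jp|\le Ct|x|^{-n-\alpha-j},\qquad|\nabla^j\partial_t^ip|\le C|x|^{-n-i\alpha-j}\quad(i\ge1).$$
Let $\{v=0\}=\{t\ge\tau(x)\}$ in $B_{\rho_0}\times(-t_1,t_1)$. By Duhamel's formula for $u$, near the origin $v$ is the sum of a smooth function and
$$G(x,t)=\int_{-t_1}^t\int_{\R^n}p(x-y,t-s)\,\mu(y,s)\,dy\,ds .$$
For small $r$ we write $a\lesssim b$ if $a\le C_\eps r^{-\eps}b$ for all $\eps>0$. We work in the box $|x|<r$, $|t|\le r^m+\sup_{B_r}|\tau|\lesssim r^m$, and split $G$ according to the size of $|y|$.

Let $G_0$ be the contribution of $|y|<4r$, and let $t\le\tau(x)$. Semiconvexity and $|\tau|\lesssim r^m$ in $B_{8r}$ give $|\nabla\tau|\lesssim r^{m/2}$ in $B_{4r}$. On the support of $\mu$ we have $t-s\le\tau(x)-\tau(y)$. Hence $t-s\lesssim r^m$ and $|x-y|\gtrsim(t-s)r^{-m/2}$. It follows that
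$$G_0(x,t)\lesssim\int_0^{r^m}\lambda\,(\lambda r^{-m/2})^{-\alpha}\,d\lambda\lesssim r^{m(2-\alpha/2)}\le r^{m+2-\alpha}.$$

Let $G_\rho$ be the contribution of a dyadic shell $\rho\le|y|<2\rho$, with $4r\le\rho\le\rho_0/2$. There $t-s\lesssim\rho^m$ on the support of $\mu$, so
$$|\nabla^jG_\rho|\lesssim\rho^{2m-\alpha-j},\qquad|\nabla\partial_tG_\rho|\lesssim\rho^{m-\alpha-1}\le r^{1-\alpha},\qquad|\partial_t^2G_\rho|\lesssim\rho^{-\alpha}.$$
For the contribution of the remaining $y$ these derivatives are bounded. We sum over the $O(|\log r|)$ shells, fix an integer $d>2m$, and apply Taylor's formula to $v-G_0$. This gives a polynomial $\Pi_r$ of degree less than $d$ and a number $b_r$ such that
$$|v(x,t)-\Pi_r(x)-b_rt|\lesssim r^{m+2-\alpha}$$
at the points of the box with $t\le\tau(x)$. Evaluating at $(0,0)$ and $(0,-r^m)$ we find $b_r\to-J(0)\ne0$. Evaluating at $(x,\tau(x))$ we get $|\tau+\Pi_r/b_r|\lesssim r^{m+2-\alpha}$ in $B_r$.

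The coefficients of order $j$ of $\Pi_r/b_r$ and $\Pi_{2r}/b_{2r}$ therefore differ by $\lesssim r^{m+2-\alpha-j}$. They converge at this rate if $j<m+2-\alpha$, and are themselves $\lesssim r^{m+2-\alpha-j}$ otherwise. The limits define $-\Pi$.
\end{proof}

\begin{thm}\label{thm:dim}
Let $1\le\alpha<2$, let $K$ be smooth away from the origin, and let $u$ solve \eqref{problem}. Then
$$\dim_{\mathcal H}\big\{t:\ u_t\text{ is discontinuous at some point of }\R^n\times\{t\}\big\}\le\frac{n-1}{4-\alpha}.$$
In particular, if $n\le3$, then for almost every $t$ the function $u_t$ is continuous at every point of $\R^n\times\{t\}$.
\end{thm}

\begin{proof}
The set $\Sigma$ is covered by countably many graphs $t=\tau(x)$ as above, so we consider the critical values of one such $\tau$. At a critical point $x$ let $m(x)$ be the supremum of the $m$ for which $\tau(y)-\tau(x)=O(|y-x|^m)$. By Lemma \ref{lem:impact}, $m(x)\ge2$. The image of $\{m(x)=\infty\}$ has dimension at most $n/m$ for every $m$, hence dimension zero.

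Fix $0<\delta<2-\alpha$, and let $m=m(x)$ be finite. By the definition of $m$, the lowest order term of the polynomial in Lemma \ref{lem:exp} exists and has degree exactly $m$. As $2-\alpha\le1$, this polynomial $\Pi_x$ is homogeneous. So $x$ belongs to one of the countably many sets $E_{m,N}$ of critical points at which
$$|\tau(y)-\tau(x)-\Pi_x(y-x)|\le N|y-x|^{m+\delta}\quad\text{for }|y-x|\le1/N,$$
with $\Pi_x\ne0$ homogeneous of integer degree $m$.

Let $x,x'\in E_{m,N}$ with $r=|x-x'|$ small. The two expansions differ by at most $Cr^{m+\delta}$ in $B_r(x')$. Comparing their derivatives at $x'$ we get
$$|\nabla^j\Pi_x(x'-x)|\le Cr^{m+\delta-j},\qquad1\le j\le m-1 .$$
The case $j=1$ and Euler's identity give $|\tau(x')-\tau(x)|\le Cr^{m+\delta}\le Cr^{2+\delta}$. The case $j=m-1$ gives a nonzero linear form $\ell_x$ with $|\ell_x(x'-x)|\le Cr^{1+\delta}$. Thus $E_{m,N}$ is tangent to a hyperplane at each of its points, and so it is covered by countably many Lipschitz hypersurfaces. Therefore $\dim_{\mathcal H}\tau(E_{m,N})\le(n-1)/(2+\delta)$. We conclude by letting $\delta\uparrow2-\alpha$.
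\end{proof}

We do not know whether this set of times is null when $n\ge4$.

\section{Optimality of the space derivative. The range $\alpha<1$.}\label{sec:opt}

Impact points occur for every $\alpha$. Take $T>1$, $\phi=0$ and $\psi=t-1-|x|^2/(1+|x|^2)$. Then $u=0$ for $t\le1$, so $(0,1)\in\Sigma$, and $v(\cdot,1)$ vanishes only at the origin. We now show that Lemma \ref{lem:space} is sharp, in this example and at any impact point where contact does not take place simultaneously in a whole neighborhood.

\begin{thm}
Let $1\le\alpha<2$ and let $u$ solve \eqref{problem}. Then $\nabla u(\cdot,t)$ has the modulus of continuity $C\omega_\alpha$, uniformly in $t$. Let $z_0\in\Sigma$, and assume that $v(\cdot,t_0)$ does not vanish identically near $x_0$. Then in no neighborhood of $z_0$ does $\nabla u(\cdot,t)$ have a modulus $\omega$, independent of $t$, with $\int_0^1\omega(r)r^{-\alpha}\,dr<\infty$. In particular there is no $C^{1,\alpha-1+\eps}$ bound in space near $z_0$, for any $\eps>0$.
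\end{thm}

\begin{proof}
The first claim is Lemma \ref{lem:space}. If such a modulus $\omega$ existed, $\LL v$ would be continuous near $z_0$. Since $v_t=\LL v+f$ in $\{v>0\}$, we would have $v_t\le-J(z_0)/2$ in $\{v>0\}$ near $z_0$. All nearby points $(x,\tau(x))$ would be impact points, so $\nabla\tau=0$ near $x_0$ by Theorem \ref{thm:time}. Then $v(\cdot,t_0)=0$ near $x_0$, a contradiction.
\end{proof}

Below the critical order the jumps of $u_t$ are no longer confined to horizontal points.

\begin{thm}
Let $0<\alpha<1$ and let $u$ solve \eqref{problem}. Then $u_t$ is discontinuous exactly on $\Sigma$. The set $\Sigma$ is relatively open in $\Gamma$ and is locally a graph $t=\tau(x)$ of class $C^{1,\beta}$, across which $Dv$ jumps from $J\,(\nabla\tau,-1)$ to $0$.
\end{thm}

\begin{proof}
As $v$ is bounded and Lipschitz, $G=\LL v+f$ is continuous. By Lemma \ref{lem:point}, $v_t=G$ in $\{v>0\}$ and $G\le0$ on $\Gamma$. Let $z_0\in\Gamma$. Since $v_t\le G^+$ on the vertical line through $z_0$, the right time derivative of $v$ at $z_0$ is zero. If $J(z_0)=0$, then $v(x_0,\cdot)$ is differentiable at $t_0$. By semiconvexity, $v_t$ lies between the backward and forward difference quotients of step $s$, up to an error $Cs$. Hence $v_t$ is continuous at $z_0$.

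If $J(z_0)>0$, then $G(z_0)=-J(z_0)$, so $v_t\le-J(z_0)/2$ in $\{v>0\}$ near $z_0$. Therefore $\{v=0\}=\{t\ge\tau(x)\}$ near $z_0$, with $\tau$ Lipschitz, and every point of the graph is in $\Sigma$. For small $s$, apply \eqref{interior} to $Dv$ in the backward cylinder of radius $cs$ with top center $(x,\tau(x)-s)$. For $s\le s'\le2s$ this gives
$$|Dv(x,\tau(x)-s)-Dv(x,\tau(x)-s')|\le Cs^{\sigma(1/\alpha-1)} .$$
So $Dv$ has a limit from below on the graph, attained at a power rate. If $|x-x'|=s^2$, the same estimate \eqref{interior} gives $|Dv(x,\tau(x)-s)-Dv(x',\tau(x)-s)|\le Cs^\sigma$. Thus $Dv$ is H\"older continuous up to the graph from below. Since $v_t$ stays away from zero, the remaining claims follow.
\end{proof}

In the example above $\tau$ is not constant. So for $\alpha<1$ the time derivative is discontinuous at every time of an interval, and the Lipschitz bound in \eqref{basic} cannot be improved to $C^1$ in space.

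\end{document}
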